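\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\G}{\mathcal G}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\WF}{\operatorname{WF}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Global marked Poincar\'e rigidity]{Marked Poincar\'e rigidity for locally symmetric\\ and generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

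\begin{abstract}
The marked Poincar\'e determinant of a closed negatively curved manifold records the unstable volume expansion around each closed geodesic. Butt, Erchenko, Humbert, Lefeuvre and Wilkinson conjectured that it determines the metric up to homothety. They proved this near a real hyperbolic metric, under an extra curvature or spectral hypothesis. In every dimension $n\ge3$, we prove the conjecture when one metric is locally symmetric, when one metric is generic, and when the two metrics are conformal. No closeness or pinching is assumed. Our arguments also show that a generic negatively curved metric is determined by its marked length spectrum.
\end{abstract}
\maketitle

\section{Introduction}

In this paper, we recover a negatively curved metric from the periodic unstable Jacobians of its geodesic flow, provided the metric is locally symmetric or generic. The competing metric is only required to be negatively curved.

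Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge3$. We write $\Met$ for the space of smooth metrics of negative sectional curvature on $M$, with the $C^\infty$ topology. Two metrics $g,g_0$ are called \emph{homothetic} if $\psi^*g=cg_0$ for a constant $c>0$ and a diffeomorphism $\psi$ homotopic to the identity. They are called \emph{isometric} if one can take $c=1$.

\subsection{Marked Poincar\'e rigidity}
Let $\phi^t$ be the geodesic flow of $g\in\Met$. Each nontrivial free homotopy class $c$ contains one closed geodesic. If it has length $\mathcal L_g(c)$ and is tangent to $v$, set
\[
\mathcal P_g(c)=\big|\det\big(D_v\phi^{\mathcal L_g(c)}|_{E^u}\big)\big|.
\]
The function $\mathcal L_g$ is the \emph{marked length spectrum}. The function $\mathcal P_g$ is the \emph{marked Poincar\'e determinant} (MPD) of Butt, Erchenko, Humbert, Lefeuvre and Wilkinson \cite{BEHLW}. Homothetic metrics have the same MPD, and these authors conjectured the converse.

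\begin{conjecture}[\cite{BEHLW}]
If $g,g_0\in\Met$ and $\mathcal P_g=\mathcal P_{g_0}$, then $g$ and $g_0$ are homothetic.
\end{conjecture}

The two-dimensional statement is known, as explained in \cite{BEHLW}. For $n\ge3$, they prove it when $g_0$ is real hyperbolic, $g$ is $C^N$-close to $g_0$, and one of three further conditions holds: the normalized total scalar curvatures agree; the Lichnerowicz Laplacian of $g_0$ is injective on TT tensors; or $g$ is conformal to $g_0$. Our main result removes the closeness and the further conditions, and covers all symmetric types.

\begin{theorem}\label{t:sym}
Let $g_0\in\Met$ be locally symmetric. A metric $g\in\Met$ satisfies $\mathcal P_g=\mathcal P_{g_0}$ if and only if it is homothetic to $g_0$.
\end{theorem}

The conjecture also holds for most metrics in the sense of Baire.

\begin{theorem}\label{t:gen}
There is a residual set $\mathcal R\subset\Met$ with the following property. If $g_0\in\mathcal R$, $g\in\Met$ and $\mathcal P_g=\mathcal P_{g_0}$, then $g$ is homothetic to $g_0$.
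\end{theorem}

Finally, it holds in every conformal class.

\begin{theorem}\label{t:conf}
If $g,g_0\in\Met$ are conformal and $\mathcal P_g=\mathcal P_{g_0}$, then $g=cg_0$ for a constant $c$.
\end{theorem}

\begin{remark}
We do not prove the conjecture in full. We leave open the case of two non-conformal metrics, neither of which is locally symmetric or in $\mathcal R$.
\end{remark}

\subsection{Marked length spectrum rigidity}
Burns and Katok \cite{BK} conjectured that $\mathcal L_g$ determines $g$ up to isometry. For $n\ge3$, this is known in a conformal class (Katok \cite{Ka}), when one metric is locally symmetric (Hamenst\"adt \cite{Ha99}, using \cite{BCG}), and for nearby metrics (Guillarmou--Lefeuvre \cite{GL}). Theorems \ref{t:sym} and \ref{t:conf} are the MPD counterparts of the second and first of these results. The counterpart of Theorem \ref{t:gen} appears to be new, and we obtain it at the same time.

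\begin{theorem}\label{t:mls}
The set $\mathcal R$ can be chosen so that, for $g_0\in\mathcal R$, every $g\in\Met$ with $\mathcal L_g=\mathcal L_{g_0}$ is isometric to $g_0$.
\end{theorem}

One step of the proof is to show that the two flows are smoothly conjugate. Under pinching assumptions, such regularity results for equal length spectra are due to Hamenst\"adt \cite{Ha93} and Gogolev--Rodriguez Hertz \cite{GRH1,GRH3}.

\subsection{Rigidity of entropies and of Lyapunov exponents}
Butler \cite{Bu} characterized negatively curved locally symmetric metrics by the full Lyapunov spectra of their closed geodesics. The MPD retains only one number per closed geodesic.

A recent preprint of OpenAI \cite{OAI} gives a proof of Katok's entropy conjecture. Its hypothesis amounts to $\log\mathcal P_g$ being proportional to $\mathcal L_g$. In Theorem \ref{t:sym}, $\log\mathcal P_g$ is proportional to $\mathcal L_{g_0}$ instead, and nothing is known in advance about $\mathcal L_g$. We use no result of \cite{OAI}, but it is the closest work in method. The contracting dynamics on jets of leaves and densities in Section \ref{s:jets} appears there too, as does the final appeal to \cite{BFL,BCG}.

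\subsection{Strategy of the proof}
\subsubsection*{Cross-ratios}
The MPD determines a H\"older cross-ratio on the boundary at infinity. We expand it in the jets of the stable and unstable leaves and of their conditional measures. If two metrics have the same MPD, then suitable truncations of the two expansions agree exactly. The truncation uses a small part of non-stationary normal form theory \cite{GK,KS}. Extracting smooth functions from matching periodic data is in the spirit of the matching function technique of \cite{GRH1}.

\subsubsection*{Locally symmetric metrics}
We differentiate the truncated identity along the Zariski tangent spaces of the fractal sets formed by the jets. Either the horizontal part of the boundary map is smooth, or the horizontal space of the symmetric metric is a subquotient of $E^u\otimes E^u$. The second alternative makes the Lyapunov exponents of $g$ too small to have the prescribed sum.

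\subsubsection*{Generic metrics}
At one closed geodesic, the Birkhoff invariants produce a Jordan block which singles out the smooth coordinates. For flows in dimension three, the first Birkhoff invariant is used in a related way in \cite{DLVY,GRH2}. This gives a smooth conjugacy. A Baire argument then shows that, generically, every X-ray transform for $g_0$ is an X-ray transform for $g$. Comparing singularities, we find that the conjugacy comes from an isometry.

\subsection*{Organization of the paper}
Section \ref{s:prelim} introduces the cross-ratios and a regularity lemma, and Section \ref{s:jets} expands the cross-ratios. Theorem \ref{t:sym} is proved in Section \ref{s:sym}, Theorems \ref{t:gen} and \ref{t:mls} in Section \ref{s:gen}, and Theorem \ref{t:conf} in Section \ref{s:conf}.

\section{Preliminaries}\label{s:prelim}

\subsection{The space of geodesics}
Put $m=n-1$ and $\Gamma=\pi_1(M)$. An oriented geodesic of $\widetilde M$ is determined by its backward and forward endpoints $(\xi,\eta)$. The space $\G$ of these pairs does not depend on the metric. It is homotopy equivalent to $S^m$, hence simply connected.

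Each $g\in\Met$ makes $\G$ a smooth symplectic manifold $(\G_g,\omega_g)$. It is the base of the principal $\R$-bundle $S^g\widetilde M$, on which the contact form $\alpha_g$ is a connection with curvature $\omega_g$. Fixing $\xi$ or $\eta$ gives the smooth Lagrangian leaves $W^u(\xi)$ and $W^s(\eta)$, with tangent spaces $E^u$ and $E^s$. The flip $\iota(\xi,\eta)=(\eta,\xi)$ exchanges the two foliations, and $\iota^*\omega_g=-\omega_g$.

The identity $\G_{g_0}\to\G_g$ is locally bi-H\"older. It lifts to an equivariant H\"older orbit equivalence $H:S^{g_0}\widetilde M\to S^g\widetilde M$. By a \emph{smooth conjugacy} we mean an equivariant diffeomorphism $S^{g_0}\widetilde M\to S^g\widetilde M$ which commutes with the flows and covers the identity of $\G$.

\subsection{Two cross-ratios}
A \emph{rectangle} consists of four geodesics $(\xi,\eta)$, $(\xi',\eta)$, $(\xi,\eta')$, $(\xi',\eta')$. For a small rectangle, let $B_g$ be the symplectic area enclosed by its four leaves. This is the holonomy of $\alpha_g$, also known as the temporal distance.

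For $v\in S^g\widetilde M$, the Sasaki metric gives a density $e(v)$ on the space $E^u$ at the geodesic of $v$. Let $d,d'$ be densities on $E^u$ at two geodesics with a common endpoint. We call them \emph{parallel} if
\[
\frac{d/e(v_t)}{d'/e(v_t')}\longrightarrow1
\]
whenever $v_t,v'_t$ are tangent to these geodesics, tend to the common endpoint, and satisfy $\operatorname{dist}(v_t,v'_t)\to0$.

Along $W^u(\xi)$, the parallel families are the constant multiples of a smooth density $\nu^u_\xi$, the conditional Liouville measure. The flip gives densities $\nu^s_\eta$ on the stable leaves. Since $|\omega_g^m|$ is a continuous invariant pairing between densities on $E^u$ and on $E^s$, the parallel families along $W^s(\eta)$ are the multiples of $|\omega_g^m|/\nu^s_\eta$. Set
\begin{equation}\label{e:Theta}
\Theta=\log\frac{\nu^s_\eta\otimes\nu^u_\xi}{|\omega_g^m|},\qquad
T_g=\Theta(\xi',\eta')-\Theta(\xi',\eta)-\Theta(\xi,\eta')+\Theta(\xi,\eta).
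\end{equation}
The normalizing constants cancel in $T_g$, which is the logarithm of the holonomy of parallel transport around the rectangle.

Local leaves and the logarithms of their densities are uniformly bounded in every $C^r$; see for instance \cite{LMM}. They vary H\"older continuously in $C^0$, and hence in every $C^r$ by interpolation.

\begin{lemma}\label{l:cross}
If $\mathcal P_g=\mathcal P_{g_0}$, then $T_g=T_{g_0}$. If $\mathcal L_g=\mathcal L_{g_0}$, then $B_g=B_{g_0}$. If $g_0$ is locally symmetric, then $T_{g_0}$ is a nonzero constant multiple of $B_{g_0}$.
\end{lemma}

\begin{proof}
Suppose $\mathcal P_g=\mathcal P_{g_0}$. Compared through $H$, the two logarithmic unstable Jacobians are H\"older cocycles with the same periods. By Liv\v sic's theorem they are cohomologous. So for some $\Gamma$-invariant H\"older function $\psi$, the rule $e_{g_0}(v)\mapsto e^{\psi(v)}e_g(Hv)$ is a well-defined isomorphism of the density bundles over $\G$. It preserves parallelism because $\psi$ and $H$ are uniformly continuous. Thus $T_g=T_{g_0}$.

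If $\mathcal L_g=\mathcal L_{g_0}$, Liv\v sic's theorem gives a continuous conjugacy covering the identity of $\G$. It preserves the strong foliations, and hence temporal distances.

In the locally symmetric case, $e(\phi^tv)=e^{ht}e(v)$ for a constant $h>0$. So $e$ is parallel along strong leaves, and $T_{g_0}=\pm hB_{g_0}$.
\end{proof}

\subsection{Propagation of smoothness}

\begin{lemma}\label{l:boot}
Let $\Gamma$ act smoothly on a manifold $\mathcal Y$, and let $f:\G_g\to\mathcal Y$ be equivariant and locally H\"older. Suppose $f$ is smooth on a nonempty open subset of some unstable leaf, and on a nonempty open subset of some stable leaf. Then $f$ is smooth.
\end{lemma}

\begin{proof}
Fix a large time $t_0$. Points with dense forward $\phi^{t_0}$-orbit in $S^gM$ form a dense union of strong stable leaves. So there is such a point $v$ over the given piece of unstable leaf.

Choose $\gamma_k\in\Gamma$ so that $v_k=\gamma_k\phi^{kt_0}v$ stays in a compact set. Let $f_k$ be $f$ on the local unstable manifold of $v_k$ of a small fixed radius, written in uniformly smooth charts. The $f_k$ are uniformly $\alpha$-H\"older for some $\alpha\in(0,1)$, and they are smooth for large $k$. Moreover
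\[
f_{k+1}=R_k\circ f_k\circ S_k .
\]
Here $S_k$ represents $\phi^{-t_0}$ and satisfies $\|DS_k\|\le1/2$, while $R_k$ represents one of finitely many elements of $\Gamma$. Both are uniformly smooth.

Fix $l$ so large that $2^{-l}\|DR_k\|\le1/2$, and put $a_k=\|D^lf_k\|_\infty$. Interpolation gives $\|D^jf_k\|_\infty\le C(1+a_k)^{(j-\alpha)/(l-\alpha)}$ for $1\le j\le l$. In $D^lf_{k+1}$, the term containing $D^lf_k$ is at most $a_k/2$. Every other term contains either one derivative of $f_k$ of order less than $l$, or at least two derivatives of total order at most $l$. Hence
\[
a_{k+1}\le a_k/2+C(1+a_k)^{(l-2\alpha)/(l-\alpha)},
\]
and $a_k$ is bounded.

By density and Arzel\`a--Ascoli, $f$ is smooth along all unstable leaves, with locally uniform bounds. The same holds along stable leaves. Journ\'e's lemma \cite{Jo} says that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth.
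\end{proof}

\section{Expansion of the cross-ratios}\label{s:jets}

Fix $g,g_0\in\Met$. Let $\Omega=S^{g_0}M$, and let $\theta$ be the time-one map of the flow of $g_0$. We lift points of $\Omega$ to the universal cover and make all choices equivariantly.

\subsection{Jets of leaves}
For $x\in\Omega$ with geodesic $(\xi,\eta)$, a transversal through $H(x)$ gives Darboux coordinates $(u,s)\in\R^m\times\R^m$ on $\G_g$. We choose them so that the local leaves through $x$ are $W^u=\{s=0\}$ and $W^s=\{u=0\}$. The charts are Borel in $x$ and uniformly smooth. The change of coordinates $F_x$ from $x$ to $\theta x$ is a Poincar\'e map. Using adapted norms, we arrange that $D_0F_x^{-1}|_{E^u}$ and $D_0F_x|_{E^s}$ have norm at most $e^{-2c}$, for some $c>0$. We do the same for $g_0$.

Fix $N\ge2$. Consider Lagrangian submanifolds crossing $W^u(\xi)$ transversally, each with a positive density defined up to a constant factor. Let $J_g(\xi)$ be the manifold of their jets at the crossing point, of order $N+1$ for the submanifold and $N$ for the density. In the chart at $x$, the submanifold is $\{u=\nabla\varphi(s)\}$ and the density is $e^{\sigma(s)}|ds|$. Coordinates on $J_g(\xi)$ are the derivatives at $0$ of $\varphi$, of orders $1$ to $N+2$, and of $\sigma$, of orders $1$ to $N$. We single out
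\[
q=\nabla\varphi(0),\qquad U=\nabla^2\varphi(0),\qquad w=\nabla\sigma(0).
\]
Thus $q$ is the crossing point. For Lagrangians crossing $W^s(\eta)$, we write $\{s=\nabla\varphi'(u)\}$ and $e^{\sigma'(u)}|du|$, and call the corresponding coordinates $p,V,w'$.

For each $\eta'\ne\xi$, the pair $(W^s(\eta'),\nu^s_{\eta'})$ has a jet for each of the two metrics. These pairs of jets form a set
\[
Y(\xi)\subset J_g(\xi)\times J_{g_0}(\xi),
\]
which is a locally H\"older graph over $W^u(\xi)$. We translate the coordinates at $x$ so that the point $\eta'=\eta$ is the origin. Let $\BB^u$ be a small closed coordinate ball, and put $Y^u_x=Y(\xi)\cap\BB^u$.

Let $\Psi_x$ be the change of jet coordinates from $\theta x$ to $x$. It is uniformly smooth and fixes $0$. Filtering by the order of the derivatives, with $\varphi$ before $\sigma$, makes $D_0\Psi_x$ block triangular. Its diagonal blocks are positive symmetric powers of $D_0F_x^{-1}|_{E^u}$, for the two metrics. We weight the blocks in the norm so that the off-diagonal part is small, and then shrink the ball. This gives
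\begin{equation}\label{e:contract}
\|D\Psi_x\|\le e^{-c}\ \text{ on }\BB^u,\qquad \Psi_x(Y^u_{\theta x})\subset Y^u_x .
\end{equation}
The ball depends on $N$, but $c$ does not. Exchanging stable and unstable, and $\theta$ with $\theta^{-1}$, defines $\BB^s$ and $Y^s_x$ with the same properties.

\subsection{The local model}
Given $a\in\BB^s$ and $b\in\BB^u$, represent their $g$-components by polynomials $\varphi',\sigma'$ and $\varphi,\sigma$. The two Lagrangians meet at a point $(u,s)$ near $0$. Put
\[
\Theta^T=\sigma(s)+\sigma'(u)-\log\det\big(1-\nabla^2\varphi'(u)\nabla^2\varphi(s)\big),\qquad
\Theta^B=\varphi(s)+\varphi'(u)-u\cdot s .
\]
Define $T_{g,x}(a,b)=\Theta^T(a,b)-\Theta^T(a,0)-\Theta^T(0,b)+\Theta^T(0,0)$, and define $B_{g,x}$ from $\Theta^B$ in the same way. These functions are uniformly smooth and vanish when $a=0$ or $b=0$.

\begin{lemma}\label{l:model}
\emph{(i)} On $Y^s_x\times Y^u_x$, the functions $T_{g,x}$ and $B_{g,x}$ agree with the cross-ratios $T_g$ and $B_g$ up to $O((|a|+|b|)^{N+1})$. Their $N$-jets at the origin do not depend on the chart.

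\emph{(ii)} The mixed Hessian of $B_{g,x}$ at the origin is $p\cdot q$. That of $T_{g,x}$ is
\begin{equation}\label{e:hess}
w\cdot p+w'\cdot q+\tr(VU)+w_0\cdot Vq+w_0'\cdot Up,
\end{equation}
where $w_0=\nabla\sigma(0)$ and $w_0'=\nabla\sigma'(0)$ are computed for the two leaves through $x$.
\end{lemma}

\begin{proof}
Up to a constant, $\Theta^T$ is the expression \eqref{e:Theta} for the two Lagrangians with their densities. The function $\Theta^B$ is the difference of primitives of $u\cdot ds$ on the two Lagrangians. So for any representatives of the jets, the alternating sums have a chart-independent meaning, and for actual leaves they are the cross-ratios. We orient rectangles accordingly.

Put $\varepsilon=|a|+|b|$. The intersection point has size $O(\varepsilon)$. Passing to other representatives with bounded derivatives moves it by $O(\varepsilon^{N+2})$ and changes $\Theta^T,\Theta^B$ by $O(\varepsilon^{N+1})$. This proves (i). For (ii), substitute $s=p+Vq+O(\varepsilon^3)$ and $u=q+Up+O(\varepsilon^3)$.
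\end{proof}

\subsection{An exact identity}
Fix an ergodic $\theta$-invariant probability measure and a number $\kappa>0$. Choose $D$ with $c(D+1)\ge2\kappa+2$, and take $N=2D$.

The operator $\sL f=f\circ\Psi_x$ carries functions on $\BB^u$ at $x$ to functions at $\theta x$. It induces a bounded invertible cocycle on the space $\sP^u_x$ of $D$-jets at $0$ of functions vanishing at $0$. We identify such jets with polynomials. By Oseledets' theorem, $\sP_x^u=\sP_x^{u,\le}\oplus\sP_x^{u,>}$ almost everywhere. The two summands collect the exponential decay rates which are at most $\kappa$ and greater than $\kappa$, respectively. The same notation applies on the stable side, in backward time.

\begin{lemma}\label{l:lift}
The following hold for almost every $x$.

\emph{(i)} There is a linear map $f\mapsto\hat f$ from $\sP^{u,\le}_x$ to $C^\infty(\BB^u)$, measurable in $x$ and commuting with $\sL$, such that $\hat f$ has $D$-jet $f$. If $f$ depends only on the jets for one metric, or only on their crossing point, then so does $\hat f$.

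\emph{(ii)} There is $\kappa'\in(\kappa,\kappa+1)$ such that $\sup_{\BB^u}|\sL^kf|=O(e^{-\kappa'k})$ for each polynomial $f\in\sP^{u,>}_x$.
\end{lemma}

\begin{proof}
By \eqref{e:contract} and induction on the order, every derivative of a $k$-fold composition of the maps $\Psi$ is $O(e^{-ck})$. So if $r$ has zero $D$-jet, then
\begin{equation}\label{e:flat}
\|\sL^kr\|_{C^l}\le C_l\,e^{-c(D+1)k}\|r\|_{C^{l+D+1}}.
\end{equation}
For (i), let $f_k$ be the polynomial at $\theta^{-k}x$ such that $\sL^kf_k$ has jet $f$. Then $|f_k|=O(e^{(\kappa+1)k})$, and $\sL f_{k+1}-f_k$ has zero $D$-jet. By \eqref{e:flat}, the limit $\hat f=\lim\sL^kf_k$ exists in every $C^l$. It has the stated properties, since $\Psi_x$ acts separately on the two factors and on their crossing points.

For (ii), let $f^i$ be the jet of $\sL^if$. Then $|f^i|=O(e^{-\kappa'i})$ for a suitable $\kappa'$. Write $\sL^kf=f^k+\sum_{i<k}\sL^{k-i-1}(\sL f^i-f^{i+1})$ and apply \eqref{e:flat}.
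\end{proof}

By Lemma \ref{l:model}(i), the Taylor polynomial of $T_{g,x}$ of degree at most $D$ in each of $a$ and $b$ is a bounded invariant section of $\sP^s\otimes\sP^u$. In forward time, the product of a stable summand of rate $\lambda$ and an unstable summand of rate $\lambda'$ has exponent $\lambda-\lambda'$. So this section has only components with $\lambda=\lambda'$. Let $T^\kappa_{g,x}$ be the function obtained from its component in $\sP^{s,\le}\otimes\sP^{u,\le}$ by lifting both factors. Define $B^\kappa_{g,x}$ likewise.

\begin{proposition}\label{p:exact}
If $T_g=T_{g_0}$, then $T^\kappa_{g,x}=T^\kappa_{g_0,x}$ on $Y^s_x\times Y^u_x$ for almost every $x$. The same holds with $B$ in place of $T$.
\end{proposition}

\begin{proof}
Let $\mathcal F^u_x$ be the space of restrictions to $Y^u_x$ of the lifts $\hat f$, and define $\mathcal F^s_x$ similarly. Let $R\in\mathcal F^s_x\otimes\mathcal F^u_x$ be the difference of the two sides. Put
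\[
R_k=(\sL^k\otimes\sL^k)R\in\mathcal F^s_{\theta^{-k}x}\otimes\mathcal F^u_{\theta^kx}.
\]
The values of $R_k$ are values of $R$ at points with $|a|,|b|=O(e^{-ck})$. At these points $T_{g,x}-T_{g_0,x}=O(e^{-c(N+1)k})$, by Lemma \ref{l:model}(i). Taylor remainders, and the differences $\hat f-f$, are $O(e^{-c(D+1)k})$. The components in $\sP^{s,>}\otimes\sP^{u,>}$ are $O(e^{-2\kappa'k})$ by Lemma \ref{l:lift}(ii), with $\kappa'$ chosen for both sides. Hence
\begin{equation}\label{e:upper}
\sup|R_k|=O(e^{-2\kappa'k}).
\end{equation}

On the other hand, $\sL:\mathcal F^u_x\to\mathcal F^u_{\theta x}$ is well defined and onto. The dimension is therefore nonincreasing along orbits, hence almost everywhere constant, and this map is invertible. In the quotient norms from $\sP^{u,\le}$, the inverse of $\sL^k$ has norm $O(e^{(\kappa+\epsilon)k})$ for every $\epsilon>0$. The same is true on the stable side.

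On a set of measure greater than $1/2$, the quotient norms are uniformly equivalent to the sup norms. By the ergodic theorem, both $\theta^kx$ and $\theta^{-k}x$ lie in this set for infinitely many $k$. If $R\ne0$, then $\sup|R_k|\ge C^{-1}e^{-2(\kappa+\epsilon)k}$ for these $k$. This contradicts \eqref{e:upper}. The proof for $B$ is identical.
\end{proof}

\section{Locally symmetric metrics}\label{s:sym}

Let $g_0$ be locally symmetric, with maximal curvature $-1$, and suppose $\mathcal P_g=\mathcal P_{g_0}$. Our aim is to show that the Anosov splitting of $g$ is smooth. For this we may pass to a finite cover. So we assume that $\Gamma$ lies in the identity component $G$ of the isometry group of $(\widetilde M,g_0)$.

Let $K\subset G$ be the stabilizer of a unit vector, which is connected, and let $A$ be the group of transvections along its geodesic. Then $\Omega=\Gamma\backslash G/K$ and $\G_{g_0}=G/KA$. We have
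\[
\mathfrak g=\fn_2^-\oplus\fn_1^-\oplus\fk\oplus\fa\oplus\fn_1\oplus\fn_2 ,
\]
where $\fn=\fn_1\oplus\fn_2$ is the unstable space and $\fn_j$ has Lyapunov exponent $j$. Each nonzero $\fn_j$ is an irreducible $\fk$-module, and $\fn_1$ is faithful. With $m_j=\dim\fn_j$ and $k\ge2$, the possibilities are as follows.
\[
\begin{array}{c|cccc}
&\R H^{m+1}&\mathbb CH^k&\mathbb HH^k&\mathbb OH^2\\\hline
\fk&\mathfrak{so}(m)&\mathfrak u(k-1)&\mathfrak{sp}(k-1)\oplus\mathfrak{sp}(1)&\mathfrak{spin}(7)\\
(m_1,m_2)&(m,0)&(2k-2,1)&(4k-4,3)&(8,7)
\end{array}
\]
In all cases $m_2<m_1$, and $\fk$ acts on $\fn_2$ through all of $\mathfrak{so}(m_2)$.

We use Section \ref{s:jets} with the Liouville measure of $g_0$ and $\kappa=2$. By Moore's theorem, the time-one map is ergodic on $\Gamma\backslash G$. Let $E=\bigoplus_{\lambda>0}E_\lambda$ be the Oseledets splitting of the unstable cocycle of $g$ over $\theta$. The two unstable Jacobians are cohomologous, so
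\begin{equation}\label{e:trace}
\dim E=m_1+m_2,\qquad \sum_\lambda\lambda\dim E_\lambda=m_1+2m_2 .
\end{equation}

\subsection{The algebraic hull}
In a Borel choice of frames, the unstable cocycle of $g_0$ takes values in $K\times\R^*$, where $t\in\R^*$ acts on $\fn_j$ by $t^j$. Let $\mathbf H\subset GL(E)\times K\times\R^*$ be the algebraic hull of the pair of unstable cocycles \cite[\S9.2]{Zi}. After a measurable change of frames, the pair takes values in $\mathbf H$. In these frames, every invariant measurable subbundle of a tensor construction in $E$ and $\fn$ is a constant $\mathbf H$-invariant subspace. We also recall that invariant measurable subbundles split along the Oseledets decomposition.

The projection $\mathbf H\to K$ is onto. Otherwise the $K$-valued cocycle would reduce to a proper closed subgroup, contradicting ergodicity on $\Gamma\backslash G$. So a maximal compact subgroup of $\mathbf H$ maps onto $K$, and its Lie algebra contains a copy of $\fk$ which projects isomorphically. This makes each $E_\lambda$ an orthogonal $\fk$-module. Invariant subbundles and equivariant maps become $\fk$-submodules and $\fk$-module maps, graded by the exponents.

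\subsection{Tangent spaces to the sets of jets}
For a subset $Y$ of a manifold and $z\in Y$, let $T_zY$ be the common kernel of the differentials $d_zf$, where $f$ is smooth and vanishes on $Y$ near $z$. Choosing such functions with independent differentials shows that, near $z$, the set $Y$ lies in a submanifold $\mathcal Z$ with $T_z\mathcal Z=T_zY$. At nearby points $z'\in Y$ we have $T_{z'}Y\subset T_{z'}\mathcal Z$. In particular, the dimension is upper semicontinuous.

Put $Z^u_x=T_0Y^u_x$ and $Z^s_x=T_0Y^s_x$. These spaces are invariant. They are measurable for the completed measure, because their annihilators are obtained by projecting Borel sets.

The crossing points for $g$ and $g_0$ give equivariant linear maps $dq:Z^u\to E$ and $dQ:Z^u\to\fn$. On the stable side we have $dp$ and $dP:Z^s\to\fn^-$. On $\ker dq$, the map $dU$ is equivariant, with values in $\mathrm{Sym}^2E$.

\begin{lemma}\label{l:onto}
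The map $dQ:Z^u_x\to\fn$ is onto for almost every $x$.
\end{lemma}

\begin{proof}
Fix $\xi$ and $d$. The points $z\in Y(\xi)$ with $\dim T_zY(\xi)=d$ are covered by countably many $d$-dimensional submanifolds $\mathcal Z$, with $T_z\mathcal Z=T_zY(\xi)$ at such points. If $dQ$ is not onto at $z$, then the corresponding geodesic is a critical value of the smooth projection from $\mathcal Z$ to $W^u(\xi)\subset\G_{g_0}$. The claim follows from the theorems of Sard and Fubini.
\end{proof}

Set $\fn'=dQ(\ker dq)$. It is graded and $K$-invariant, so it is the sum of some of the $\fn_j$.

\begin{lemma}\label{l:sub}
As graded $\fk$-modules, $\fn/\fn'$ is a subquotient of $E$, and $\fn'$ is a subquotient of $E\otimes E$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:onto}, $dQ$ induces a surjection $dq(Z^u)\to\fn/\fn'$. This is the first claim.

By Proposition \ref{p:exact}, the smooth function $T^\kappa_{g,x}-T^\kappa_{g_0,x}$ vanishes on $Y^s_x\times Y^u_x$. Its derivative in $b$ along a vector of $Z^u_x$ is a smooth function of $a$ which vanishes on $Y^s_x$. So its mixed Hessian vanishes on $Z^s_x\times Z^u_x$.

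On vectors in Oseledets spaces with rates at most $2$, truncation does not change the mixed Hessian. The jets of the $g_0$-leaves form smooth submanifolds. By Lemmas \ref{l:cross} and \ref{l:model}, the mixed Hessian of $T_{g_0,x}$ on $Z^s_x\times Z^u_x$ is therefore $h\,\omega_{g_0}(dP\,\cdot,dQ\,\cdot)$, with $h\neq0$. Let $\zeta'\in\ker dp$ and $\zeta\in\ker dq$ have rates at most $2$. Then \eqref{e:hess} gives
\begin{equation}\label{e:key}
\tr\big(dV(\zeta')\,dU(\zeta)\big)=h\,\omega_{g_0}\big(dP(\zeta'),dQ(\zeta)\big).
\end{equation}

The exponents of $\fn$ are at most $2$, so the vectors $dQ(\zeta)$ fill $\fn'$. By the flip symmetry, the vectors $dP(\zeta')$ fill the sum of the corresponding $\fn_j^-$. The form $\omega_{g_0}$ pairs these two spaces nondegenerately. So by \eqref{e:key}, $dU(\zeta)=0$ implies $dQ(\zeta)=0$. Thus $dU(\zeta)\mapsto dQ(\zeta)$ is an equivariant surjection from a subbundle of $\mathrm{Sym}^2E$ onto $\fn'$.
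\end{proof}

\begin{lemma}\label{l:rep}
We have $\fn'\subset\fn_2$.
\end{lemma}

\begin{proof}
Suppose instead that $\fn_1\subset\fn'$. By Lemma \ref{l:sub}, $\fn_1$ occurs in $(E\otimes E)_1\subset E_{<1}\otimes E_{<1}$, and $\fn_2$ occurs in $E_2\oplus(E\otimes E)_2$. In particular, $\fk$ embeds in $\mathfrak{so}(E_{<1})$. We show that $\dim E_{<1}\ge m_1$ and $E=E_{\le2}$. Then the sum of the exponents is less than $m_1+2m_2$, contradicting \eqref{e:trace}.

\emph{Real case.} Comparing dimensions of Lie algebras gives $\dim E_{<1}\ge m$.

\emph{Complex case.} Comparing ranks gives $\dim E_{<1}\ge2k-2=m_1$. Since $\fn_2\neq0$, the space $E$ has an exponent in $[1,2]$. This accounts for the one remaining dimension.

\emph{Quaternionic and octonionic cases.} The action of $\fk$ integrates to the simply connected cover of $K$. Let $z$ be the central involution of its factor $Sp(k-1)$ or $Spin(7)$. It acts by $-1$ on $\fn_1$ and trivially on $\fn_2$.

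A nonzero real module on which $z=-1$ has dimension at least $m_1$. For $Spin(7)$, this is because every weight has a Weyl orbit with at least $8$ elements. For $Sp(k-1)$, every weight has an orbit with at least $2k-2$ elements, and the irreducible complex modules with $z=-1$ are of quaternionic type.

Write $E=E^+\oplus E^-$ for the eigenspaces of $z$. Since $\fn_1$ occurs in $E_{<1}\otimes E_{<1}$, we have $E^-_{<1}\ne0$. Since $\dim E<2m_1$, it follows that $E^-=E^-_{<1}$, and this space has dimension at least $m_1$.

Now $(E^-\otimes E^-)_2=0$, so $\fn_2$ occurs in $E^+_2\oplus(E^+\otimes E^+)_2$. Therefore the image of $\fk$ in $\mathfrak{so}(E^+_{\le2})$ surjects onto $\mathfrak{so}(m_2)$. Hence $\dim E^+_{\le2}\ge m_2$, and $E=E^-_{<1}\oplus E^+_{\le2}$.
\end{proof}

\subsection{Smoothness of the boundary map}
Let $G_1\supset KA$ be the closed connected subgroup with Lie algebra $\mathfrak g_1=\fn_2^-\oplus\fk\oplus\fa\oplus\fn_2$. Consider the projection
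\[
\varpi:\G_g=G/KA\longrightarrow G/G_1 .
\]

\begin{lemma}\label{l:horiz}
The map $\varpi$ is smooth on $\G_g$.
\end{lemma}

\begin{proof}
An unstable leaf has the form $\{y\exp(Q_1+Q_2)KA:Q_j\in\fn_j\}$ with $y\in G$, and on it $\varpi=y\exp(Q_1)G_1$. By Lemma \ref{l:boot} and the flip symmetry, it suffices to show that $Q_1$ is a smooth function of the $g$-coordinate $q$ on an open piece of one leaf.

By Lemma \ref{l:rep} and Fubini, there is $\xi$ such that $dQ_1$ vanishes on $\ker dq\subset T_zY(\xi)$ for a dense set of $z\in Y(\xi)$. Restrict to an open subset $Y$ of $Y(\xi)$ on which $\dim T_zY(\xi)$ is constant. After shrinking, $Y$ lies in a submanifold $\mathcal Z$ with $T_z\mathcal Z=T_zY$ for all $z\in Y$.

The set $q(Y)$ is open, so by Sard's theorem $q|_{\mathcal Z}$ is a submersion at some point of $Y$. Take coordinates $(q,r)$ on $\mathcal Z$ near that point. The function $Q_1$ is smooth on $\mathcal Z$, and $\partial_rQ_1$ vanishes on $Y$ by continuity. A smooth function on $\mathcal Z$ which vanishes on $Y$ has zero differential at every point of $Y$. By induction, all derivatives of $\partial_rQ_1$ vanish on $Y$.

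Let $z,z'\in Y$ lie over $q,q'$. Since $Y$ is an $\alpha$-H\"older graph for some $\alpha>0$, Taylor's formula on $\mathcal Z$ gives, for every $l$,
\[
Q_1(z')=\sum_{|\beta|\le l}\frac{\partial_q^\beta Q_1(z)}{\beta!}(q'-q)^\beta+O\big(|q'-q|^{\alpha(l+1)}\big),
\]
locally uniformly. So, as a function of $q$, $Q_1|_Y$ has locally uniform expansions of every order with continuous coefficients. It is smooth by the converse of Taylor's theorem.
\end{proof}

\begin{lemma}\label{l:diffeo}
The identity map $\G_g\to\G_{g_0}$ is a diffeomorphism.
\end{lemma}

\begin{proof}
We first show that it is smooth. If $m_2=0$, this is Lemma \ref{l:horiz}. Suppose $m_2>0$.

Push forward the Poisson bivector $\omega_g^{-1}$ by $\varpi$. Since the leaves are Lagrangian, the result at the geodesic $yKA$ has the form $y\cdot\Pi(y)$, where
\[
\Pi(y)\in\fn_1^-\wedge\fn_1\subset\Lambda^2(\mathfrak g/\mathfrak g_1).
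\]
The function $\Pi$ is continuous on $\Gamma\backslash G$ and $KA$-equivariant. The group $A$ acts trivially on $\fn_1^-\wedge\fn_1$. By ergodicity, $\Pi$ is a constant fixed by $KA$.

We have $\Pi\ne0$. Indeed, $\varpi$ is onto, so it is a submersion at some point. If $\Pi=0$, the covectors pulled back at that point form an isotropic subspace of dimension $2m_1>m$, which is impossible.

The group $G_1$ contains an element $\mathsf w$ which reverses the base vector, so that $\iota(yKA)=y\mathsf wKA$. From $\iota^*\omega_g=-\omega_g$ we get $\mathsf w\Pi=-\Pi$. The stabilizer of $\Pi$ in $\mathfrak g_1$ contains $\fk\oplus\fa$ and is normalized by $KA$ and by $\mathsf w$. So it is either $\fk\oplus\fa$ or $\mathfrak g_1$. It is not $\mathfrak g_1$, because $G_1$ is connected and $\mathsf w\Pi\ne\Pi$.

Hence $yKA\mapsto y\cdot\Pi$ is an immersion of $G/KA$ into $\Lambda^2T(G/G_1)$. Its composition with the continuous map $\G_g\to G/KA$ is $\varpi_*\omega_g^{-1}$, which is smooth. So $\G_g\to G/KA$ is smooth.

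In all cases, $\omega_{g_0}^m/\omega_g^m$ is now a continuous $\Gamma$-invariant function on $\G_g$. It is constant by transitivity, and nonzero by Sard's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sym}]
Suppose $\mathcal P_g=\mathcal P_{g_0}$. By Lemma \ref{l:diffeo}, the two foliations of $\G_g$ are smooth. Their lifts to $\ker\alpha_g$ are $E^s$ and $E^u$, so the Anosov splitting of $g$ is smooth.

By Benoist--Foulon--Labourie \cite{BFL}, a negatively curved geodesic flow with smooth Anosov splitting is smoothly conjugate to a locally symmetric one. By Besson--Courtois--Gallot \cite{BCG} (see \cite{Ru} for the octonionic case), the metric is then locally symmetric. Mostow rigidity shows that $g$ is homothetic to $g_0$. The converse is the homothety invariance of the MPD.
\end{proof}

\section{Generic metrics}\label{s:gen}

\subsection{From one closed geodesic to a smooth conjugacy}
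Consider a primitive closed geodesic of $g_0$ whose unstable multipliers $\mu_1,\dots,\mu_m\in\mathbb C$ are multiplicatively independent. Its Poincar\'e map $F$ has a Birkhoff normal form
\begin{equation}\label{e:birk}
u_i\mapsto\mu_iu_i\Big(1+\sum_jb_{ij}u_js_j\Big)+O(4),\qquad
s_i\mapsto\mu_i^{-1}s_i\Big(1-\sum_jb_{ij}u_js_j\Big)+O(4),
\end{equation}
with $b_{ij}=b_{ji}$. The coordinates are complex linear combinations of real Darboux coordinates, with $\omega_{g_0}=\sum du_i\wedge ds_i$ and with the local leaves as axes. We call the geodesic \emph{generic} if, in addition,
\[
b_{ij}\ne0\quad\text{and}\quad \beta_i:=b_{ii}+\sum_jb_{ij}\ne0\qquad\text{for all }i,j.
\]

These are countably many open, dense, conjugation-invariant conditions on hyperbolic symplectic $3$-jets. By Klingenberg--Takens \cite{KT}, an arbitrarily small perturbation of the metric puts the jet of the Poincar\'e map of a given primitive closed geodesic in any open dense invariant set. Closed geodesics vary continuously with the metric in $\Met$. So the metrics which have a generic closed geodesic form a residual set.

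\begin{proposition}\label{p:conj}
Suppose $g_0$ has a generic closed geodesic. If $g\in\Met$ satisfies $\mathcal P_g=\mathcal P_{g_0}$, then some constant multiple of $g$ is smoothly conjugate to $g_0$. If $\mathcal L_g=\mathcal L_{g_0}$, then $g$ itself is.
\end{proposition}

\begin{proof}
Rescale both metrics so that the geodesic has $g_0$-length $1$. It gives a fixed point $x$ of $\theta$. Let $\mu'_1,\dots,\mu'_m$ be its unstable multipliers for $g$. We apply Section \ref{s:jets} to the Dirac mass at $x$, using the chart \eqref{e:birk} for $g_0$, with $\kappa$ larger than all $\log|\mu_i|$ and $\log|\mu_j'|$.

\emph{Step 1: isolating the smooth coordinates.}
Pull back a Lagrangian $\{u=q+\cdots\}$ by $F$. The new parameter on it is $\tilde s_i=\mu_is_i(1+\sum_jb_{ij}q_js_j+\cdots)$. Its Jacobian is $(\prod_i\mu_i)(1+\sum_i\beta_iq_is_i+\cdots)$. So, to first order,
\[
\sL q_i=\mu_i^{-1}q_i,\qquad \sL w_i=\mu_i^{-1}(w_i-\beta_iq_i).
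\]
At $q=0$, the slope $w$ is simply multiplied by $\mu^{-1}$. Hence $w_0=0$ in \eqref{e:hess}, and likewise $w_0'=0$.

The eigenvalues of $\sL$ on polynomials in the $g_0$-jets are the monomials $\mu^{-\alpha}$ with $\alpha\in\mathbb N^m\setminus\{0\}$. Degree one arises only from $q$ and $w$. By independence, the generalized eigenspace of $\mu_i^{-1}$ is two-dimensional. Its lifts are spanned by functions $\hat q_i,\hat w_i$ with linear parts $q_i,w_i$. The $\hat q_i$ depend only on the crossing point, and they are smooth linearizing coordinates on the local unstable leaf. We define $\hat p_i,\hat w_i'$ on the stable side in the same way.

By Lemma \ref{l:model}(ii), the components of $T^\kappa_{g_0,x}$ and $B^\kappa_{g_0,x}$ in this eigenspace are
\[
\hat p_i\otimes\hat w_i+\hat w_i'\otimes\hat q_i\qquad\text{and}\qquad\hat p_i\otimes\hat q_i .
\]
Since $\Psi_x(Y^u_x)\subset Y^u_x$, the identity of Proposition \ref{p:exact} survives when a polynomial in $\sL$ is applied in the second variable. Apply the spectral projector at $\mu_i^{-1}$, followed in the case of $T$ by $1-\mu_i\sL$. The $g_0$-side becomes a nonzero multiple of $\hat p_i\otimes\hat q_i$, which does not vanish identically on $Y^s_x\times Y^u_x$. So $\mu_i^{-1}$ is also an eigenvalue on the $g$-side. That is,
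\[
\mu_i=\prod_j(\mu_j')^{\alpha_{ij}},\qquad\alpha_{ij}\in\mathbb N .
\]

\emph{Step 2: the multipliers agree.}
The group generated by the $\mu'_j$ has rank at least $m$, so they too are independent. If $\mathcal P_g=\mathcal P_{g_0}$, then $\prod\mu_i^2=\prod(\mu_j')^2$. So each column of $(\alpha_{ij})$ sums to $1$. No row is zero, so it is a permutation matrix.

If $\mathcal L_g=\mathcal L_{g_0}$, then Step 1 for $B$ applies with the metrics exchanged. So $(\alpha_{ij})$ has an inverse with entries in $\mathbb N$, and again it is a permutation matrix.

Thus we may assume $\mu_i'=\mu_i$, and use a Birkhoff chart for $g$ as well. Step 1 now shows that $\hat p_i\otimes\hat q_i$ is a constant multiple of the corresponding product for $g$. So $\hat q_i$ and $\hat p_i$ are nonzero multiples of the linearizing coordinates of $g$. The identity $\G_g\to\G_{g_0}$ is therefore a local diffeomorphism along both leaves through $x$. By Lemma \ref{l:boot}, applied to this map and to its inverse, it is a diffeomorphism.

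\emph{Step 3: the symplectic forms are proportional.}
At the fixed point, invariance gives $\omega_g=\sum a_i\,du_i\wedge ds_i$ with $a_i\neq0$. So $F$ has Birkhoff coordinates for $\omega_g$ with linear part $(u_i,a_is_i)$. There are no quadratic resonances, so changes of coordinates tangent to the identity do not alter the resonant cubic coefficients. In the new coordinates these coefficients are $b_{ij}/a_j$, and they must be symmetric. As $b_{ij}\ne0$, all $a_i$ equal one real number $a$.

Write $\omega_g=\omega_{g_0}(\mathsf A\,\cdot,\cdot)$. The endomorphism $\mathsf A$ is smooth and invariant, and it preserves $E^u$. On the local unstable leaf of $x$, in the coordinates $\hat q$, the entries of $\mathsf C=(\mathsf A-a)|_{E^u}$ satisfy
\[
\mathsf C_{ij}(0)=0,\qquad \mathsf C_{ij}(\hat q)=(\mu_i/\mu_j)^k\,\mathsf C_{ij}(\mu_1^{-k}\hat q_1,\dots,\mu_m^{-k}\hat q_m).
\]
By independence, all their Taylor coefficients at $0$ vanish. Letting $k\to\infty$ gives $\mathsf C=0$. The translates of this local leaf are dense, so $\mathsf A=a$ on $E^u$ everywhere. Since $E^s$ is Lagrangian for both forms, $\omega_g=a\,\omega_{g_0}$.

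\emph{Step 4: the conjugacy.}
The connections $\alpha_g$ and $a\alpha_{g_0}$ have the same curvature over the simply connected manifold $\G$. So there is a smooth isomorphism of $\R$-bundles with connection, unique up to the flow. It intertwines the $\Gamma$-actions up to a homomorphism $\chi:\Gamma\to\R$. Thus $\mathcal L_g(\gamma)=a\mathcal L_{g_0}(\gamma)+\chi(\gamma)$. Replacing $\gamma$ by $\gamma^{-1}$ gives $\chi=0$, and then $a>0$. Hence $a^{-2}g$ is smoothly conjugate to $g_0$. If the marked length spectra agree, then $a=1$.
\end{proof}

\subsection{From a smooth conjugacy to an isometry}
Let $\mathcal X\subset\Met\times\Met$ be the set of pairs $(g_0,g)$ which are smoothly conjugate but not isometric. Let $\mathrm{pr}$ be the projection to the first factor.

\begin{proposition}\label{p:baire}
The set $\mathrm{pr}(\mathcal X)$ is meager in $\Met$.
\end{proposition}

Let $(\mathcal W_i)$ be a countable base of the topology of $\mathcal X$. The boundaries of the closed sets $\overline{\mathrm{pr}(\mathcal W_i)}$ have meager union. Suppose that $(g_0,g)\in\mathcal X$ and that $g_0$ is outside this union. Then
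\begin{equation}\label{e:baire}
g_0\in\operatorname{int}\overline{\mathrm{pr}(\mathcal W)}\quad\text{for every neighborhood $\mathcal W$ of $(g_0,g)$ in $\mathcal X$.}
\end{equation}
We will deduce that $g$ is isometric to $g_0$, which is a contradiction.

For a symmetric $2$-tensor $f$, let $I_gf(c)$ be the average of $f(\dot\gamma,\dot\gamma)$ over the closed $g$-geodesic in the class $c$. We use three known facts, with constants depending on $g$.

First, the slice lemma \cite{Eb,GL}: if $g'$ is $C^{r+1}$-close to $g$, then for a diffeomorphism $\psi$ close to the identity, $f=\psi^*g'-g$ is divergence-free and $C^r$-small. Second, by \cite[\S2]{GL}, for small $f$,
\begin{equation}\label{e:taylor}
\big\|\mathcal L_{g+f}/\mathcal L_g-1-\tfrac12I_gf\big\|_{\ell^\infty}\le C\|f\|_{C^3}^2 .
\end{equation}
Third, $I_g$ is injective on divergence-free tensors \cite{CS}. The H\"older stability estimate of Gou\"ezel--Lefeuvre \cite{GoL} and interpolation then give $\tau\in(0,1)$ such that
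\begin{equation}\label{e:stab}
\|f\|_{C^1}\le C\|I_gf\|_{\ell^\infty}^{\tau}\|f\|_{C^3}^{1-\tau}\qquad\text{for divergence-free }f.
\end{equation}

\begin{lemma}\label{l:range}
There is $k$ such that, for every function $h\in C^k(M)$, some $C^1$ symmetric $2$-tensor $f$ satisfies $I_gf=I_{g_0}(hg_0)$.
\end{lemma}

\begin{proof}
Put $\delta=\tau/4$. Choose $r$ so large that interpolation gives $\|f\|_{C^3}^{1+\delta\tau}\le C\|f\|_{C^1}$ whenever $\|f\|_{C^r}\le1$. For divergence-free $f$ of this size, \eqref{e:stab} gives
\begin{equation}\label{e:lip}
\|f\|_{C^3}^{1+\delta}\le C\|I_gf\|_{\ell^\infty}.
\end{equation}

Apply \eqref{e:baire} to the set $\mathcal W$ of pairs whose second metric is $\epsilon$-close to $g$ in $C^{r+1}$, for a small $\epsilon$. For some $k\ge3$, the closure of $\mathrm{pr}(\mathcal W)$ contains all smooth metrics in a $C^k$-ball around $g_0$.

Let $h\in C^k(M)$. For small $t>0$, choose a pair in $\mathcal W$ whose first metric is within $t^2$ of $(1+th)g_0$ in $C^3$. Use the slice lemma to replace its second metric by $g+f_t$, where $f_t$ is divergence-free and $\|f_t\|_{C^r}\le1$. The two metrics of the pair have the same marked length spectrum, and so do $g_0$ and $g$. Applying \eqref{e:taylor} at $g$ and at $g_0$ gives
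\[
\|I_gf_t-tI_{g_0}(hg_0)\|_{\ell^\infty}\le C\|f_t\|_{C^3}^2+C_ht^2 .
\]
Insert this in \eqref{e:lip}. If $\epsilon$ is small enough, independently of $h$, the term $\|f_t\|_{C^3}^2$ is absorbed. We get $\|f_t\|_{C^3}\le C_ht^{1-\delta}$.

So $\tilde f_t=f_t/t$ satisfies
\[
\|\tilde f_t\|_{C^3}\le C_ht^{-\delta},\qquad\|I_g\tilde f_t-I_{g_0}(hg_0)\|_{\ell^\infty}\le C_ht^{1/2}.
\]
By \eqref{e:stab}, $\|\tilde f_t-\tilde f_{t/2}\|_{C^1}\le C_ht^{\tau/4}$. Hence $\tilde f_{2^{-j}}$ converges in $C^1$, and the limit is the required tensor.
\end{proof}

Let $\Phi:S^{g_0}M\to S^gM$ be the smooth conjugacy. It preserves $E^s\oplus E^u$ and the flow, hence the contact forms. Let $\phi^t$, $X$ and $\alpha$ denote the flow, its generator and the contact form on $S^{g_0}M$, and let $\pi$ denote the projections to $M$.

Let $\mathcal V_0$ be the vertical bundle of $g_0$, and let $\mathcal V$ be the pullback by $\Phi$ of the vertical bundle of $g$. Both are Lagrangian subbundles of $\ker\alpha$, transverse to $E^s$ and to $E^u$.

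\begin{lemma}\label{l:cone}
For every nonzero $\zeta\in\mathcal V_0$, there is $t\in\R$ with $D\phi^t\zeta\in\mathcal V$.
\end{lemma}

\begin{proof}
Use $d\alpha$ to identify $\ker\alpha$ with the set of covectors annihilating $X$. This identification commutes with the flow. If $\zeta$ is based at $v\in S_y^{g_0}M$, it corresponds to $\pi^*\vartheta$ for some nonzero $\vartheta\in T_y^*M$ with $\vartheta(v)=0$.

Choose a smooth function $\rho$ with $\rho(y)=0$, $d_y\rho=\vartheta$, and Hessian positive on $v$. Let $h\in C^k(M)$ equal $\max(-\rho,0)^{k+1}$ near $y$, and take $f$ from Lemma \ref{l:range}. Put $\mathsf f_0=h\circ\pi$ and $\mathsf f_1(v')=f(\Phi v',\Phi v')$. By Liv\v sic's theorem, $\mathsf f_0-\mathsf f_1=X\psi$ with $\psi$ H\"older.

The functions $\mathsf f_0,\mathsf f_1$ are finite sums of smooth functions times pullbacks by $\pi$ and by $\pi\circ\Phi$, respectively. So among covectors annihilating $X$, their wavefront sets lie in $\mathcal V_0$ and $\mathcal V$. In particular, $\WF(X\psi)$ avoids $E^s\cup E^u$.

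We now use the radial source estimate \cite[Theorem E.52]{DZ} for $X$ and for $-X$; see also \cite[\S2]{Gu}. For a volume-preserving Anosov flow, it gives the following: if $\psi$ has positive Sobolev regularity and $\WF(X\psi)$ avoids $E^s\cup E^u$, then so does $\WF(\psi)$. As $t\to\pm\infty$, the direction of $D\phi^t\zeta$ approaches $E^u$ or $E^s$. So for large $t_0$, the function
\[
\int_{-t_0}^{t_0}(\mathsf f_0-\mathsf f_1)\circ\phi^t\,dt=\psi\circ\phi^{t_0}-\psi\circ\phi^{-t_0}
\]
is microlocally smooth at $\zeta$.

Suppose that $D\phi^t\zeta\notin\mathcal V$ for all $t$. Then the contribution of $\mathsf f_1$ is microlocally smooth at $\zeta$. Since $g_0$ has no conjugate points, so is the contribution of $\mathsf f_0$ from $|t|\ge t_1$, for any small $t_1>0$. Thus $\int_{-t_1}^{t_1}\mathsf f_0\circ\phi^t\,dt$ is microlocally smooth at $\zeta$.

For $v'$ near $v$, however, $t\mapsto\rho(\pi\phi^tv')$ has a nondegenerate minimum $\rho_*(v')$ on $[-t_1,t_1]$. We have $\rho_*(v)=0$ and $d_v\rho_*=\pi^*\vartheta$. By the Morse lemma with parameters, the last integral equals $\max(-\rho_*,0)^{k+3/2}$ times a smooth positive function near $v$. Its wavefront set contains $\zeta$, a contradiction.
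\end{proof}

\begin{proof}[Proof of Proposition \ref{p:baire}]
Under $\Phi$, the space $\mathcal V_0(v)$ becomes a Lagrangian family of normal Jacobi fields along the $g$-geodesic of $\Phi(v)$. By Lemma \ref{l:cone}, each field in this family has a zero. The focal times of a Lagrangian family are isolated, and a real vector space is not a countable union of proper subspaces. So all these fields vanish at a common time $t(v)$.

This time is unique, because $g$ has no conjugate points. It is bounded, because $D\phi^t\mathcal V_0$ tends uniformly to $E^u$ or $E^s$ as $t\to\pm\infty$. So it is continuous in $v$. It is smooth because zeros of nonzero Jacobi fields are simple.

Put $\Phi'(v)=\phi_g^{t(v)}\Phi(v)$ and $y=\pi\circ\Phi'$. For vertical $\zeta$ we have
\[
dy(\zeta)=dt(\zeta)\,\Phi'(v).
\]
Suppose that $dt\ne0$ at some point of a fiber of $S^{g_0}M$. Near that point in the fiber, $y$ is a function of $t$ alone, with derivative $\Phi'(v)$. Then $\Phi(v)$ is a function of $t$ alone. This contradicts injectivity, since the fiber has dimension $m\ge2$. So $t$ and $y$ are constant on fibers, and they descend to $M$.

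Differentiating along the flow gives $dy(v)=(1+dt(v))\Phi'(v)$ for every $g_0$-unit vector $v$. Hence $|dy(v)|_g=|1+dt(v)|$. Replacing $v$ by $-v$ gives $dt=0$, so $y^*g=g_0$. The map $y$ lifts to a $\Gamma$-equivariant isometry of the universal covers. It is therefore a diffeomorphism homotopic to the identity. This contradicts $(g_0,g)\in\mathcal X$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:gen} and \ref{t:mls}]
Let $\mathcal R$ be the set of metrics which have a generic closed geodesic and do not lie in $\mathrm{pr}(\mathcal X)$. It is residual by Proposition \ref{p:baire}. For $g_0\in\mathcal R$, Proposition \ref{p:conj} gives a smooth conjugacy to a multiple of $g$, or to $g$ itself if $\mathcal L_g=\mathcal L_{g_0}$. That metric is isometric to $g_0$, since $g_0\notin\mathrm{pr}(\mathcal X)$.
\end{proof}

\section{Conformal metrics}\label{s:conf}

Once the Liouville currents are identified, we follow Katok's conformal argument \cite{Ka}.

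\begin{proof}[Proof of Theorem \ref{t:conf}]
A $\Gamma$-invariant Radon measure $\lambda$ on $\G$ determines a finite flow-invariant measure $\lambda^g$ on $S^gM$. By Abramov's formula, its entropy, extended homogeneously to finite measures, does not depend on $g$. The integral of the logarithmic unstable Jacobian against $\lambda^g$ is the same for $g$ and $g_0$, by Liv\v sic's theorem.

The multiples of the Liouville measure are the only invariant measures for which these two numbers are equal \cite{BR}. So the two Liouville measures come from proportional measures on $\G$. After rescaling $g$ by a constant, they come from the same $\lambda$.

Write $g=e^{2f}g_0$. The total mass of $\lambda^g$ is at most $\int e^{f\circ\pi}\,d\lambda^{g_0}$. Indeed, this inequality holds for measures carried by a closed geodesic, since closed geodesics minimize length in their class. It extends to all $\lambda$ by the density of multiples of such measures. Dividing by the volume of the unit sphere and using H\"older's inequality gives
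\[
\Vol(g)\le\int_Me^f\,d\mathrm{vol}_{g_0}\le\Vol(g)^{1/n}\Vol(g_0)^{1-1/n}.
\]
Thus $\Vol(g)\le\Vol(g_0)$, and by symmetry the volumes are equal. So equality holds in H\"older's inequality, and $f$ is constant.
\end{proof}

\end{document}
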